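\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\IN{{\mathbb N}}
\def\IH{{\mathbf H}}
\def\cT{{\cal T}}
\def\cF{{\cal F}}
\def\alt{{\rm alt}}
\DeclareMathOperator{\bcd}{bcd}
\DeclareMathOperator{\dir}{dir}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE \bf On Bounded-Cohomological Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper concerns the general question of which graded vector spaces occur as the bounded cohomology of a discrete group; see \cite{Gr}, \cite{Mo06} for the theory and its uses. Write $H^n_b(G)$ for bounded cohomology with trivial real coefficients. Following L\"oh \cite{Lo}, the \emph{bounded-cohomological dimension} of $G$ is
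\begin{equation*}
\bcd(G) := \sup\{n : H^n_b(G) \neq 0\}\,.
\end{equation*}
It is never $1$, because $H^1_b(G) = 0$. The problem, recorded in the introduction of \cite{FPS} and taken up in \cite{Lo}, is whether it takes any value other than $0$ and $\infty$.

\medskip
Both extreme values are common. The value $0$ is taken by amenable groups and by many non-amenable ones (\cite{MM}, \cite{Lo}, \cite{Mo22}, \cite{CFLM}). At the other end, there are finitely presented groups whose bounded cohomology is infinite dimensional in every degree $\ge 2$ \cite{FLM24}. The complete computations which come closest to an intermediate behaviour are of the following kind.

\begin{theorem} {\rm (\cite{MN}, \cite{FLM23}, \cite{Mo22})}

\medskip
The bounded cohomology of the discrete group ${\rm Homeo}_+(S^1)$, and that of Thompson's group $T$, is the polynomial ring on the bounded Euler class.
\end{theorem}

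Here each degree is finite dimensional, but $\bcd$ is still infinite. For ordinary cohomology, the theorem of Kan and Thurston \cite{KT} realizes any sequence of Betti numbers by a group. We solve the problem by proving a bounded analogue.

\begin{theorem}\label{main}
Let $n \ge 2$ and let $b_2, \dots, b_n$ be non-negative integers. There is a group $G$, generated by five elements, such that
\begin{equation*}
\dim H^k_b(G) = b_k \;\;\mbox{for } 2 \le k \le n, \qquad H^k_b(G) = 0 \;\;\mbox{for } k > n\,.
\end{equation*}
In particular, the values of $\bcd$ on finitely generated groups are exactly $0, 2, 3, 4, \dots$ and $\infty$.
\end{theorem}

The proof has a parallel in the work of Burger, Ozawa and Thom on Ulam stability \cite{BOT}. Following Rolli \cite{Ro}, they obtain almost representations of a free group by attaching bounded odd data to the syllables of a word, so that the defect is concentrated at the centre of a tripod. They then move such examples from a subgroup to the ambient group by induction. We construct groups in which analogues of these two steps account for \emph{all} of the bounded cohomology.

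For a set $D$, let $Z(D)$ be the Banach space of bounded alternating cocycles $D^3 \to \IR$. If $D$ is the set of directions at a point of a tree, this is the space of defects which can be concentrated at that point. For instance, the translation invariant elements of $Z(\IZ)$ are the coboundaries of Rolli's bounded odd sequences. In Sections 3 and 4 we prove:

\begin{theorem}\label{tripod}
For $1 \le i \le m$, let $\Lambda_i$ be a countable group acting on a countable set $D_i$ with $|D_i| \ge 3$. There is a group $G$, generated by five elements, such that
\begin{equation*}
H^n_b(G) \cong \bigoplus_{i=1}^m H^{n-2}_b\big(\Lambda_i, Z(D_i)\big), \quad \forall n \ge 2\,.
\end{equation*}
\end{theorem}

The trivial group acting on three points already gives $\bcd(G) = 2$. To reach the other degrees we construct a suspension. In ordinary cohomology one amalgamates two acyclic groups over the given one (\cite{KT}, \cite{BDH}). That method is not available here, since there is no Mayer--Vietoris sequence. In Section 5 we use instead a suitable doubly transitive action and obtain:

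\begin{theorem}\label{susp}
For every countable group $\Gamma$ there is a group $G$, generated by five elements, such that $H^{n+1}_b(G) \cong H^n_b(\Gamma)$ for all $n \ge 1$.
\end{theorem}

Our groups are variants of the kaleidoscopic groups of Duchesne, Monod and Wesolek \cite{DMW}, who also studied the cohomology of those Polish groups. We add a condition on germs, which gives access to the bounded cohomology of the abstract group and of finitely generated subgroups. Cocycles supported at the centres of tripods appear in \cite{MS} and \cite{DMW}. We also use the aligned chains of Bucher and Monod \cite{BM}, the generic tuples of Monod and Nariman \cite{MN}, and a commutator trick of the kind used by Galvin \cite{Ga}. The one substantial result quoted without proof is Theorem \ref{cc} below.

\section{Bounded cohomology: definitions and lemmas}

All groups are discrete. A \emph{$G$-module} is a real Banach space $E$ with a linear isometric action of $G$, and morphisms are bounded equivariant linear maps. The spaces $H^p_b(G,E)$ are the cohomology of
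\begin{equation*}
C^p_b(G,E) := \ell^\infty(G^{p+1},E)^G \cong \ell^\infty(G^p,E)
\end{equation*}
with the usual coboundary $\delta$. The group $G$ is \emph{boundedly acyclic} if $H^p_b(G) = 0$ for all $p > 0$.

If $E^\bullet$ is a complex of $G$-modules, bounded from below, we let $\IH^n(G,E^\bullet)$ be the total cohomology of the double complex $C^p_b(G,E^q)$. For a single module $E$ placed in degree $q$ this is $H^{n-q}_b(G,E)$.

\begin{lemma}\label{hyper} ~
\begin{itemize}
\item[{\rm (1)}] A short exact sequence of complexes induces a long exact sequence in $\IH^\bullet$.
\item[{\rm (2)}] If $E^\bullet$ is exact, then $\IH^\bullet(G,E^\bullet) = 0$. A morphism of complexes which is bijective in cohomology is bijective in $\IH^\bullet$.
\item[{\rm (3)}] If $H^p_b(G,E^q) = 0$ for all $p > 0$ and all $q$, then $\IH^\bullet(G,E^\bullet)$ is the cohomology of $(E^\bullet)^G$.
\end{itemize}
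\end{lemma}

\begin{proof}
By the open mapping theorem, $\ell^\infty(G^p,-)$ preserves exact sequences of Banach spaces. This gives (1). The double complex has finitely many terms in each total degree. Its two filtrations therefore give (3) and the first part of (2). For the second part of (2), take the mapping cone.
\end{proof}

We will use induction in the following form.

\begin{lemma}\label{ind}
Let $S$ be a $G$-set and let $E$ be a $G$-module which is the $\ell^\infty$-sum of spaces $E_s$, $s \in S$, permuted according to the action on $S$. Then $H^\bullet_b(G,E)$ is the cohomology of the $\ell^\infty$-sum of the complexes $C^\bullet_b(G_s,E_s)$, where $s$ runs through representatives of the orbits.
\end{lemma}

\begin{proof}
Taking components identifies $C^\bullet_b(G,E)$ with the $\ell^\infty$-sum of the complexes $\ell^\infty(G^{\bullet+1},E_s)^{G_s}$. The inclusion $G_s \to G$ and a $G_s$-equivariant retraction $G \to G_s$ make each of these homotopy equivalent to $C^\bullet_b(G_s,E_s)$. The maps and the prism homotopy are bounded in terms of the degree alone.
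\end{proof}

\begin{definition}
A group $G$ has commuting $\IZ$-conjugates if for every finitely generated $H < G$ there is $t \in G$ with $[H,t^kHt^{-k}] = 1$ for all $k \ge 1$.
\end{definition}

The next result rests on Monod's theorem on lamplighter groups \cite{Mo22}.

\begin{theorem}\label{cc} {\rm (\cite{CFLM})}

\medskip
A group with commuting $\IZ$-conjugates is boundedly acyclic.
\end{theorem}

\begin{corollary}\label{perm}
Assume that all stabilizers of the $G$-set $S$ have commuting $\IZ$-conjugates. Then $H^p_b(G,\ell^\infty(S)) = 0$ for $p > 0$.
\end{corollary}

\begin{proof}
The restricted direct product of the stabilizers has commuting $\IZ$-conjugates. By Theorem \ref{cc} and the open mapping theorem, there is $\kappa_p$ such that every bounded $p$-cocycle $f$ on this product has a primitive of norm at most $\kappa_p\|f\|$. Each stabilizer is a retract of the product, so the same constant works for all of them. Now apply Lemma \ref{ind}.
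\end{proof}

\begin{corollary}\label{quot}
Let $N \lhd G$ have commuting $\IZ$-conjugates and let $Q = G/N$. Let $E$ be a $Q$-module which, as a Banach space, is complemented in some $\ell^\infty(S)$. Then $H^\bullet_b(G,E) \cong H^\bullet_b(Q,E)$.
\end{corollary}

\begin{proof}
The modules $E^q = \ell^\infty(Q^{q+1},E)$ resolve $E$. Lemma \ref{ind}, applied to the first coordinate, gives $H^p_b(G,E^q) \cong H^p_b(N,\ell^\infty(Q^q,E))$. Here $N$ acts trivially on the coefficients, which are complemented in $\ell^\infty(Q^q \times S)$. So this space vanishes for $p > 0$ by Corollary \ref{perm}. Since $(E^\bullet)^G = C^\bullet_b(Q,E)$, Lemma \ref{hyper} concludes the proof.
\end{proof}

Finally, let $D$ be a non-empty set. Inserting a base point $d_0$ as first variable contracts the augmented complex of bounded alternating cochains on $D$. Hence
\begin{equation}\label{four}
0 \longrightarrow \IR \longrightarrow \ell^\infty(D) \longrightarrow \ell^\infty_\alt(D^2) \longrightarrow Z(D) \longrightarrow 0
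\end{equation}
is exact. Alternation followed by $f \mapsto \delta(f(d_0,\cdot,\cdot))$ is a bounded projection of $\ell^\infty(D^3)$ onto $Z(D)$, so Corollary \ref{quot} applies to $Z(D)$.

\section{Groups acting on labelled trees}

In this section and the next, we fix $m \ge 1$ and $(\Lambda_i,D_i)_{1 \le i \le m}$ as in Theorem \ref{tripod}. We add the group $\Lambda_0 = \IZ/2\IZ$, acting freely on a set $D_0$ of two elements. A \emph{turn} is a triple $(i,d,d')$ with $0 \le i \le m$ and $d \neq d'$ in $D_i$. Choose a sequence $(i_n,d_n,d'_n)_{n \ge 1}$ in which every turn occurs.

\medskip
We build a real tree $\cT$ with a countable set $V$ of \emph{vertices}. Each vertex has a \emph{type} $i$. It is the origin of a family of segments of equal length, its \emph{arms}, which are labelled by $D_i$.

Start with one vertex of type $0$ and its two arms. At each later step, parametrize every arm of the previous step affinely by $[0,1]$, starting from its vertex. For every $n \ge 1$:
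\begin{itemize}
\item declare the midpoint of $[2^{-n},2^{1-n}]$ to be a vertex of type $i_n$;
\item take the lower and upper halves of this interval as its arms labelled $d_n$ and $d'_n$, and call them its \emph{old} arms;
\item attach at this vertex a new segment for each remaining label in $D_{i_n}$.
\end{itemize}
Let $\cT$ be the union of all the segments.

Every branch point of $\cT$ is a vertex. The components of $\cT \setminus \{v\}$, called the \emph{directions} at the vertex $v$, correspond bijectively to its arms. We write $\dir_v(x)$ for the label of the direction containing $x$. The lengths of arms shrink by a factor of at least $4$ at each step. Hence every non-degenerate segment $[x,y]$ contains an arm, and we obtain:
\begin{equation}\label{dense}
\begin{array}{l}
\mbox{for every turn $(i,d,d')$ there is a vertex $v \in (x,y)$ of type $i$}\\
\mbox{with $\dir_v(x) = d$ and $\dir_v(y) = d'$.}
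\end{array}
\end{equation}

Let $C(v)$ be the union of the arms of $v$ and of all arms descending from them. This subtree is joined to the rest of $\cT$ only at the tips of the old arms of $v$. For $v,w$ of type $i$ and $\lambda \in \Lambda_i$, the construction provides a similarity
\begin{equation*}
c(w,\lambda,v) : C(v) \longrightarrow C(w)\,.
\end{equation*}
It takes the arm $d$ of $v$ to the arm $\lambda d$ of $w$, and it preserves the types and labels at all other vertices. We have $c(u,\mu,w)\,c(w,\lambda,v) = c(u,\mu\lambda,v)$. If $u \neq v$ is a vertex of $C(v)$ with image $u'$, then $c(w,\lambda,v)$ restricts to $c(u',1,u)$ on $C(u)$.

A \emph{neighbourhood} of a vertex $v$ is a set $\{u \in V : [v,u] \cap F = \emptyset\}$, where $F \subset V \setminus \{v\}$ is finite. It contains all vertices of all but finitely many directions at $v$.

\begin{definition}
An element $g$ of $K$ consists of a permutation of $V$ which preserves types and betweenness, together with labels $g_v \in \Lambda_i$ for the vertices $v$ of each type $i$. We require that every $v$ have a neighbourhood on which the permutation agrees with $c(gv,g_v,v)$ and all labels other than $g_v$ are trivial.
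\end{definition}

Such permutations preserve neighbourhoods, so $K$ is a group for the law $(gh)_v = g_{hv}h_v$. Its elements satisfy
\begin{equation}\label{compat}
\dir_{gv}(gw) = g_v \dir_v(w), \quad \forall v \neq w\,.
\end{equation}
Conversely, an injection satisfying (\ref{compat}) preserves betweenness in both directions, because $v \in (u,w)$ if and only if $\dir_v(u) \neq \dir_v(w)$.

The \emph{support} of $g$ is the set of $v$ with $gv \neq v$ or $g_v \neq 1$. Elements with disjoint supports commute. For a finite non-empty $S \subset V$, let $K^S$ be the group of elements whose support avoids $S$. An element $g \in K^S$ is trivial near $S$ and preserves each component of $\cT \setminus S$. Restricting $g$ to one component and extending trivially gives again an element of $K^S$.

\begin{lemma}\label{extend}
Let $S \subset V$ be finite, non-empty and closed under taking medians. Every type preserving injection $g : S \to V$, with labels $g_v$ $(v \in S)$ satisfying {\rm (\ref{compat})} on $S$, extends to an element of $K$.
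\end{lemma}

\begin{proof}
Choose finitely many arms of a vertex $v$, including the old ones. On each of them choose an interior \emph{cut point} which is not a vertex. We call the component of $v$ in the complement of the cut points a \emph{patch} at $v$. It lies in $C(v)$.

Put $c_v = c(gv,g_v,v)$. By cutting enough arms, close enough to $v$, we find patches $U_v$ $(v \in S)$ such that:
\begin{itemize}
\item each $U'_v := c_v(U_v)$ is a patch at $gv$;
\item the $U_v$ have pairwise disjoint closures, and so do the $U'_v$.
\end{itemize}
Extend $g$ by $c_v$ on $U_v \cap V$, with trivial labels away from $v$. Then (\ref{compat}) still holds. Indeed, a segment from $U_v$ to $U_w$ leaves $U_v$ at the cut point of the arm $\dir_v(w)$, and $c_v$ sends this point to the cut point of the arm $\dir_{gv}(gw)$.

We now show how to enlarge $S$ so that the patches cover a given vertex $u$ not yet covered. Let $z$ be the projection of $u$ to the convex hull of $S$.

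\medskip\noindent
(a) Suppose that $z = u$. Then $u \in (v,w)$ for some $v,w \in S$ with $(v,w) \cap S = \emptyset$. The part of $(gv,gw)$ outside the closures of $U'_v$ and $U'_w$ is a non-empty open segment. By (\ref{dense}) it contains a vertex $u'$ with the same turn as $u$.

\medskip\noindent
(b) Suppose that $z = v \in S$. The direction $d = \dir_v(u)$ contains no point of $S$, and the arm $d$ is cut since $u \notin U_v$. By (\ref{dense}), beyond the corresponding cut point of $U'_v$ there is a vertex $u'$ of the same type as $u$ with $\dir_{u'}(gv) = \dir_u(v)$.

\medskip
In both cases $u'$ lies outside the closures of all the patches $U'_w$, since these are convex and disjoint. Set $gu = u'$ and $g_u = 1$. The set $S \cup \{u\}$ is closed under medians and satisfies (\ref{compat}). A small enough patch at $u$ preserves the two conditions above.

\medskip\noindent
(c) In the remaining case $z \neq u$ is a vertex in a segment $(v,w)$ as in (a). It is not yet covered. For instance, the cut point of $U_v$ towards $w$ lies on $[v,u] \cap [v,w] = [v,z]$, so $z \notin U_v$. We add $z$ by (a), and then $u$ by (b) if this is still necessary.

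\medskip
The situation is symmetric in source and target. Going back and forth along an enumeration of $V$, we obtain a bijection satisfying (\ref{compat}) and given on each patch by a map $c_v$. It belongs to $K$.
\end{proof}

For distinct vertices $x,y$, order $[x,y]$ from $x$ to $y$. Let $\cT(x,y)$ be the component of $\cT \setminus \{x,y\}$ containing $(x,y)$. For vertices $u \le w$ in $(x,y)$, let $P(x,u,w,y)$ be the set of vertices whose projection to $[x,y]$ lies in $[u,w]$.

\begin{corollary}\label{push}
There is $t = t(x,u,w,y) \in K$, supported in $\cT(x,y)$, with the following properties, where $P = P(x,u,w,y)$:
\begin{itemize}
\item[{\rm (1)}] the sets $t^kP$, $k \in \IZ$, are pairwise disjoint;
\item[{\rm (2)}] if $h_k \in K$ is supported in $t^kP$ for each $k \ge 0$, then $\prod_{k \ge 0} h_k \in K$.
\end{itemize}
\end{corollary}

\begin{proof}
Choose $u' \in (w,y)$ with the same turn as $u$. Apply Lemma \ref{extend} to $(x,u,y) \mapsto (x,u',y)$ with trivial labels, and restrict the result to $\cT(x,y)$. The element $t$ obtained in this way preserves the order of $[x,y] \cap V$ and satisfies $tu > w$. This gives (1).

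For (2), let $e$ be the limit of the increasing sequence $t^ku$. Suppose that $e$ is a vertex. Then $t$ fixes $e$ and the direction of $x$ at $e$, so it fixes all vertices of $[x,e]$ near $e$. This is absurd, since $t$ moves every $t^ku$. Thus $e \notin V$.

The projection of a vertex to $[x,y]$ is a vertex, hence differs from $e$. So every vertex has a neighbourhood meeting only finitely many of the sets $t^kP$, $k \ge 0$. On such a neighbourhood, and on every finite set, $\prod h_k$ agrees with a finite subproduct. Therefore it belongs to $K$.
\end{proof}

Choose one extension for each of the countably many data of Lemma \ref{extend}, and one element $t(x,u,w,y)$ for each quadruple of Corollary \ref{push}. We call a subgroup $G < K$ \emph{ample} if it contains all these elements.

\begin{lemma}\label{stab}
Let $G$ be ample, and let $S \subset V$ be finite, non-empty and contained in a segment. Then $G \cap K^S$ has commuting $\IZ$-conjugates.
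\end{lemma}

\begin{proof}
Let $H < G \cap K^S$ be finitely generated. Its support avoids a neighbourhood of each point of $S$, so it meets only finitely many components of $\cT \setminus S$. We treat these one at a time.

Suppose that the component is $\cT(x,y)$, for consecutive points $x,y$ of $S$. The part of the support in it lies in some $P(x,u,w,y)$, and we take $t(x,u,w,y)$.

Otherwise the component is a direction at some $x \in S$. The segments from $x$ to the points of the support in this direction have a common non-degenerate initial part. In the interior of that part choose a vertex $z$ of non-zero type, and choose a vertex $y$ in a third direction at $z$. This part of the support lies in $P(x,z,z,y)$, and we take $t(x,z,z,y)$.

Each chosen element is supported in its own component. Their product $t$ lies in $G \cap K^S$, and $H$ and $t^kHt^{-k}$ have disjoint supports for $k \neq 0$.
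\end{proof}

\begin{proposition}\label{five}
Every countable subset of $K$ lies in a subgroup generated by five elements. In particular, there is an ample subgroup with five generators.
\end{proposition}

\begin{proof}
Fix a vertex $a$ of type $0$ and one of its two directions, $N$. Let $K(N)$ be the group of elements supported in $N$. The stabilizer $K_a$ is generated by $K(N)$ and one element $r$ which exchanges the two directions. By Lemma \ref{extend}, $K$ is doubly transitive on the vertices of type $0$, so it is generated by $K_a$ and one further element $r'$. It thus suffices to place a given sequence $g_0,g_1,\ldots \in K(N)$ in a subgroup with three generators.

Choose a vertex $z$ of non-zero type on the other side of $a$. Choose vertices $x,y$ in two different directions at $z$, neither containing $a$. Finally choose vertices $x',y'$ with $x < y$ in $(x',y')$. Put
\begin{equation*}
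t = t(x,z,z,y), \qquad s = t(x',x,y,y'), \qquad P' = P(x',x,y,y')\,.
\end{equation*}
Then $N \cap V \subset P(x,z,z,y)$ and $\cT(x,y) \cap V \subset P'$. By Corollary \ref{push}, the elements
\begin{equation*}
\hat g_j = \prod_{k \ge 0} t^kg_jt^{-k} \qquad \mbox{and} \qquad f = \prod_{j \ge 0} s^j\hat g_js^{-j}
\end{equation*}
belong to $K$, and $g_j = \hat g_j\,t\,\hat g_j^{-1}t^{-1}$. Now $f_j := s^{-j}fs^j$ is the product of $\hat g_j$ and an element supported outside $P'$. That element commutes with $t$ and $\hat g_j$. Hence $g_j = f_j\,t\,f_j^{-1}t^{-1} \in \langle f,s,t \rangle$.
\end{proof}

\section{The tripod formula and the fundamental example}

In view of Proposition \ref{five}, Theorem \ref{tripod} is a consequence of the following.

\begin{theorem}\label{formula}
For every ample subgroup $G < K$ and every $n \ge 2$,
\begin{equation*}
H^n_b(G) \cong \bigoplus_{i=1}^m H^{n-2}_b\big(\Lambda_i, Z(D_i)\big)\,.
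\end{equation*}
\end{theorem}

Let $X$ be the set of vertices of type $0$ and let $B = V \setminus X$ be the set of branch points. We will study the aligned cochains on $X$. As a complex of $G$-modules they behave like the cochains of a point. They fail to be exact only because $X$ omits the centres of tripods. The failure is measured by the induced module
\begin{equation*}
W := \mbox{the $\ell^\infty$-sum of the spaces $Z(D_{i(v)})$, $v \in B$},
\end{equation*}
where $i(v)$ is the type of $v$.

\medskip
Let $J$ be the set of \emph{half-edges} $(v,d)$, where $v \in B$ and $d \in D_{i(v)}$, with the action $g(v,d) = (gv,g_vd)$. Put $Y = X \sqcup J \sqcup B$. We realize a finite subset of $Y$ in $\cT$ by placing $(v,d)$ on the arm $d$ of $v$, sufficiently close to $v$. This defines a $K$-invariant betweenness relation on $Y$, and any three points of $Y$ have their median in $Y$.

A finite subset of $Y$ is \emph{aligned} if it is contained in a segment. For $Y' \subset Y$, let $A^q(Y')$ be the space of bounded alternating functions on the $(q+1)$-tuples which enumerate aligned subsets of $Y'$. We include the empty set, so that $A^{-1}(Y') = \IR$. With the usual coboundary this is a complex $A^\bullet(Y')$.

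We need three lemmas. The first is a version of the exactness of the aligned complex of \cite{BM}.

\begin{lemma}\label{exact}
The complex $A^\bullet(Y)$ is exact.
\end{lemma}

\begin{proof}
A non-empty finite subset of $Y$ which is closed under medians is the vertex set of a finite simplicial tree. Its aligned subsets form a contractible simplicial complex. Indeed, an aligned set containing a leaf stays aligned when the neighbour of the leaf is added, so deleting the leaf does not change the homotopy type.

Fix $o \in Y$. For an aligned set $\sigma$, let $\bar\sigma$ be the median closure of $\sigma \cup \{o\}$. It has at most $|\sigma| + 2$ points and depends monotonically on $\sigma$. By induction on $|\sigma|$, we choose aligned chains $h\sigma$, supported in $\bar\sigma$, with $\partial h\sigma = \sigma - h\partial\sigma$. Only finitely many simplicial complexes occur in each degree, so we can bound $\|h\sigma\|_1$ in terms of $|\sigma|$. The adjoint of $h$ contracts $A^\bullet(Y)$.
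\end{proof}

\begin{lemma}\label{local}
For all $n$ we have $\IH^n(G,A^\bullet(X)) \cong H^{n-1}_b(G,W)$.
\end{lemma}

\begin{proof}
Let $\cF$ be a family of aligned sets which is convex for inclusion. Write $A^\bullet[\cF]$ for the bounded alternating cochains on $\cF$, where faces outside $\cF$ are omitted from the coboundary. We will twice use the following criterion. Suppose that $\cF$ is divided into classes, each having a rank in an ordered set, such that:
\begin{itemize}
\item only finitely many ranks occur in each degree;
\item if $\tau \subset \sigma$ both lie in $\cF$, then $\tau$ is in the class of $\sigma$ or has smaller rank;
\item the complex of each class has a contraction of norm at most $1$.
\end{itemize}
Then $A^\bullet[\cF]$ is exact. To see this, take a cocycle and the least rank at which it is non-zero. Its restriction to each class of that rank is a cocycle. Subtracting the coboundary of the resulting primitives, extended by zero, clears this rank and does not affect smaller ones. The process ends after finitely many steps.

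\medskip\noindent
(1) The restriction $A^\bullet(X \cup J) \to A^\bullet(X)$ is onto. Its kernel is $A^\bullet[\cF_1]$, where $\cF_1$ consists of the aligned subsets of $X \cup J$ which meet $J$. Classify these by $S = \sigma \cap J$, with rank $|S|$.

For a given class, pick $(v,d) \in S$ and a sequence $x_k \in X$ tending to $v$ on the arm $d$. For each $\sigma$ in the class, $\sigma \cup \{x_k\}$ is in the class when $k$ is large. So $(hf)(\sigma) = \lim_k f(x_k,\sigma)$, with the limit taken along a free ultrafilter, is a contraction. Thus $A^\bullet[\cF_1]$ is exact, and Lemma \ref{hyper} gives
\begin{equation*}
\IH^n(G,A^\bullet(X)) \cong \IH^n(G,A^\bullet(X \cup J))\,.
\end{equation*}

\noindent
(2) The restriction $A^\bullet(Y) \to A^\bullet(X \cup J)$ is onto. Its kernel is $A^\bullet[\cF_2]$, where $\cF_2$ consists of the aligned sets which meet $B$. By Lemmas \ref{exact} and \ref{hyper},
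\begin{equation*}
\IH^n(G,A^\bullet(X \cup J)) \cong \IH^{n+1}(G,A^\bullet[\cF_2])\,.
\end{equation*}

\noindent
(3) Let $\cF_3 \subset \cF_2$ consist of the sets made of one point $v \in B$ and at most two half-edges at $v$. Restriction is a surjective morphism $A^\bullet[\cF_2] \to A^\bullet[\cF_3]$ with kernel $A^\bullet[\cF_2 \setminus \cF_3]$.

For $\sigma \in \cF_2 \setminus \cF_3$, let $S = \sigma \cap B$. Let $R$ be obtained from $\sigma$ by deleting the half-edges based at points of $S$; then $|R| \ge 2$. Classify by $(S,R)$, with rank $(|S|,|R|)$ in the lexicographic order.

For a given class, pick $v \in S$ and $r \in R \setminus \{v\}$. Let $j$ be the half-edge at $v$ which lies between $v$ and $r$. Adding or removing $j$ preserves the class, so $(hf)(\sigma) = f(j,\sigma)$ is a contraction. The kernel is therefore exact, and we may replace $\cF_2$ by $\cF_3$.

\medskip\noindent
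(4) Up to signs, $A^\bullet[\cF_3]$ is the $\ell^\infty$-sum over $v \in B$ of the complexes
\begin{equation*}
\IR \longrightarrow \ell^\infty(D_{i(v)}) \longrightarrow \ell^\infty_\alt(D_{i(v)}^2)
\end{equation*}
in degrees $0,1,2$. By (\ref{four}), the coboundary maps it equivariantly to $W$, placed in degree $2$, and this map is bijective in cohomology. Hence $\IH^{n+1}(G,A^\bullet[\cF_3]) \cong H^{n-1}_b(G,W)$.
\end{proof}

Let $A^\bullet_+(X)$ be the subcomplex of $A^\bullet(X)$ in degrees $\ge 0$.

\begin{lemma}\label{point}
For $n \ge 1$ we have $\IH^n(G,A^\bullet_+(X)) = 0$.
\end{lemma}

\begin{proof}
Let $X_q$ be the set of aligned $(q+1)$-subsets $S \subset X$, together with an orientation of the segment they span. For $q = 0$, an orientation means a choice of direction at the point. The group $G$ is transitive on $X_q$ by Lemma \ref{extend}. The stabilizers are the groups $G \cap K^S$, since $\Lambda_0$ acts freely on $D_0$.

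The module $A^q(X)$ is the direct summand of $\ell^\infty(X_q)$ on which reversal of the orientation acts by $(-1)^{q(q+1)/2}$. By Lemma \ref{stab} and Corollary \ref{perm}, $H^p_b(G,A^q(X)) = 0$ for $p > 0$. So by Lemma \ref{hyper} (3) we only have to compute the cohomology of the invariants.

Now $A^q(X)^G$ is $\IR$ for $q \equiv 0,3 \pmod 4$ and zero otherwise. For $q \equiv 3$ the coboundary is multiplication by $\sum_{j=0}^{q+1} (-1)^j = 1$. Thus only degree $0$ survives.
\end{proof}

\noindent
{\it Proof of Theorem {\rm \ref{formula}}:} The quotient of $A^\bullet(X)$ by $A^\bullet_+(X)$ is $\IR$, placed in degree $-1$. For $n \ge 2$, the long exact sequence and Lemmas \ref{point} and \ref{local} give
\begin{equation*}
H^n_b(G) \cong \IH^{n-1}(G,A^\bullet(X)) \cong H^{n-2}_b(G,W)\,.
\end{equation*}
Since $G$ is ample, it is transitive on the vertices of each type. Choose $v_i$ of type $i$. Lemma \ref{ind} gives
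\begin{equation*}
H^{n-2}_b(G,W) \cong \bigoplus_{i=1}^m H^{n-2}_b\big(G_{v_i},Z(D_i)\big)\,.
\end{equation*}
The homomorphism $G_{v_i} \to \Lambda_i$, $g \mapsto g_{v_i}$, is onto. Its kernel $G \cap K^{\{v_i\}}$ has commuting $\IZ$-conjugates by Lemma \ref{stab}. So Corollary \ref{quot} allows us to replace $G_{v_i}$ by $\Lambda_i$. \hfill $\square$

\bigskip
If $|D| = 3$, then $Z(D)$ is one dimensional, spanned by the orientation of a triangle. Taking $m = 1$ and $\Lambda_1$ trivial, we deduce:

\begin{corollary}
There is a finitely generated group $G$ with $H^2_b(G) \cong \IR$ and $H^n_b(G) = 0$ for all $n \ge 3$.
\end{corollary}

\section{Suspension and prescribed Betti numbers}

We now prove Theorems \ref{main} and \ref{susp}. Throughout this section $\Gamma$ is a fixed countable group. The local action to be inserted in Theorem \ref{tripod} is provided by the following.

\begin{proposition}\label{shift}
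There is a countable group $\Lambda$, acting on a countably infinite set $D$, such that
\begin{equation*}
H^p_b\big(\Lambda,Z(D)\big) \cong H^{p+1}_b(\Gamma), \quad \forall p \ge 0\,.
\end{equation*}
\end{proposition}

We look for a boundedly acyclic, doubly transitive group whose point stabilizers have the bounded cohomology of $\Gamma$, while its two-point stabilizers have none. To this end we attach to each point a copy of $\Gamma$, in which every other point marks an element.

\begin{definition}
A configuration is a non-empty countable set $M$ with a free right action of $\Gamma$, whose orbits are called fibres, together with a point $\pi(d,d') \in d$ for every ordered pair of distinct fibres $d,d'$.
\end{definition}

Every non-empty union of fibres is a subconfiguration. Actions on configurations are understood to be left actions of countable groups which commute with $\Gamma$ and satisfy $g\pi(d,d') = \pi(gd,gd')$. They need not be faithful.

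A tuple $\alpha = (\alpha_0,\dots,\alpha_q)$, $q \ge 0$, is \emph{generic} if its entries lie in distinct fibres. Its \emph{matrix} $(\gamma_{ij})_{i \neq j}$, with entries in $\Gamma$, is defined by $\pi(\alpha_i\Gamma,\alpha_j\Gamma) = \alpha_i\gamma_{ij}$.

We first show that actions can be induced and amalgamated.

\begin{lemma}\label{amalg} ~
\begin{itemize}
\item[{\rm (1)}] Let $G$ act on $M$, and let $H < G$ preserve a fibre of $M$. Assume that the action of $H$ is extended to a configuration $N \supset M$. Then there is an action of $G$ on some $M' \supset N$ extending both given actions.
\item[{\rm (2)}] Let $G$ act on $M$ and let $L$ act on a subconfiguration $M_0 \subset M$. Let $H$ be a common subgroup whose two actions agree on $M_0$ and preserve a fibre of $M_0$. Then there is an action of $G *_H L$ on some $M' \supset M$ extending both given actions.
\end{itemize}
\end{lemma}

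\begin{proof}
(1): Let $a$ be the fibre preserved by $H$, and put
\begin{equation*}
M' = M \sqcup \big(G \times_H (N \setminus M)\big)\,.
\end{equation*}
This is a union of copies $gN$, indexed by $G/H$, which meet along $M$. On each copy we transport $\pi$ from $N$. If $d \subset gN \setminus M$ and $d' \not\subset gN$, we set $\pi(d,d') = \pi(d,ga)$. The fibre $ga$ depends only on $gH$, so $\pi$ is well defined and equivariant.

\medskip\noindent
(2): Set $M_1 = M$. Applying (1) alternately to $L$ and to $G$, we obtain $M_0 \subset M_1 \subset M_2 \subset \cdots$. The group $L$ acts compatibly on the even terms, $G$ acts compatibly on the odd terms, and all these actions agree on $H$. Take the union.
\end{proof}

\begin{lemma}\label{generic}
There is an action of a countable group $\Lambda$ on a configuration $\Omega$ such that:
\begin{itemize}
\item[{\rm (1)}] every matrix is the matrix of a generic tuple;
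\item[{\rm (2)}] generic tuples with the same matrix lie in the same orbit;
\item[{\rm (3)}] the stabilizer of every generic tuple has commuting $\IZ$-conjugates.
\end{itemize}
\end{lemma}

\begin{proof}
Given an action of $G$ on $M$, we show how to meet one instance of each requirement by enlarging $G$ and $M$.

For (1), add new fibres carrying a tuple with the given matrix, and choose the remaining values of $\pi$ arbitrarily. Then apply Lemma \ref{amalg} (1) with $H$ trivial.

For (2), let $\alpha,\beta$ have the same matrix. Add two more tuples $\alpha',\beta'$ with this matrix, in disjoint sets of new fibres. For each of the pairs $(\xi,\eta) = (\alpha,\alpha'), (\alpha',\beta'), (\beta',\beta)$ and all $i,j$, set
\begin{equation*}
\pi(\xi_i\Gamma,\eta_j\Gamma) = \xi_i, \qquad \pi(\eta_i\Gamma,\xi_j\Gamma) = \eta_i\,.
\end{equation*}
No ordered pair of fibres occurs twice here. Complete $\pi$ arbitrarily and extend the action as before. For each of the three pairs, exchanging $\xi$ and $\eta$ is an involution of the subconfiguration formed by their fibres. Three applications of Lemma \ref{amalg} (2), with $L = \IZ/2\IZ$ and $H$ trivial, put $\alpha$ and $\beta$ in one orbit.

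For (3), let $H < G$ be the stabilizer of $\alpha$. It acts trivially on the union $M_0$ of the fibres of $\alpha$. Let $L = H \wr \IZ$ act trivially on $M_0$, with $H$ embedded as the factor of index $0$, and apply Lemma \ref{amalg} (2). The generator $t$ of $\IZ$ fixes $\alpha$ and satisfies $[H,t^kHt^{-k}] = 1$ for $k \neq 0$.

Start with the trivial group acting on one fibre. In one round, treat successively the countably many matrices, pairs of tuples and tuples present at the beginning of the round, and pass to the union. Let $(\Lambda,\Omega)$ be the union of a sequence of rounds. Any tuple and any finite subset of $\Lambda$ are present at the beginning of some round, so (1), (2) and (3) hold.
\end{proof}

\noindent
{\it Proof of Proposition {\rm \ref{shift}}:} Let $(\Lambda,\Omega)$ be as in Lemma \ref{generic}, and let $D = \Omega/\Gamma$. This set is infinite by (1). We compute the bounded cohomology of $\Lambda$ with coefficients in the first three modules of (\ref{four}).

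\medskip\noindent
(a) \emph{The group $\Lambda$ is boundedly acyclic.} Let $\Omega_q$ be the set of generic $(q+1)$-tuples. Choose points $\omega_k$, $k \in \IN$, in distinct fibres. The ultralimit $(hf)(\alpha) = \lim_k f(\omega_k,\alpha)$ shows that $\ell^\infty(\Omega_\bullet)$ resolves $\IR$. By (3), Corollary \ref{perm} and Lemma \ref{hyper}, $H^\bullet_b(\Lambda)$ is the cohomology of $\ell^\infty(\Omega_\bullet)^\Lambda$.

By (1) and (2), this is the complex of all bounded functions on matrices, where the $j$-th face deletes the $j$-th row and column. Bordering a matrix by a first row and column with all entries $1$ contracts this complex in positive degrees.

\medskip\noindent
(b) \emph{We have $H^p_b(\Lambda,\ell^\infty(D)) \cong H^p_b(\Gamma)$.} By (2), $\Lambda$ is transitive on $\Omega$. Fix a fibre $d$ and a point $\omega \in d$. The formula $g\omega = \omega\varphi(g)$ defines a surjective homomorphism $\varphi : \Lambda_d \to \Gamma$ with kernel $\Lambda_\omega$. Now use Lemma \ref{ind}, property (3) and Corollary \ref{quot}.

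\medskip\noindent
(c) \emph{We have $H^p_b(\Lambda,\ell^\infty_\alt(D^2)) = 0$ for all $p \ge 0$.} The map
\begin{equation*}
(d,d') \longmapsto \big(\pi(d,d'),\pi(d',d)\big)
\end{equation*}
is an equivariant bijection from the pairs of distinct fibres to the generic pairs whose matrix has both entries $1$. By (2), $\Lambda$ is thus doubly transitive on $D$, which settles $p = 0$. The module $\ell^\infty_\alt(D^2)$ is a direct summand of the bounded functions on pairs of distinct fibres. So (3) and Corollary \ref{perm} settle $p > 0$.

\medskip
Split (\ref{four}) into two short exact sequences. For $p \ge 0$, using (c), (a) and (b) in this order, we get
\begin{align*}
H^p_b\big(\Lambda,Z(D)\big) &\cong H^{p+1}_b\big(\Lambda,\ell^\infty(D)/\IR\big) \\
&\cong H^{p+1}_b\big(\Lambda,\ell^\infty(D)\big) \cong H^{p+1}_b(\Gamma)\,.
\end{align*}
\hfill $\square$

\bigskip\noindent
{\it Proof of Theorem {\rm \ref{susp}}:} Apply Theorem \ref{tripod} to the action of Proposition \ref{shift}. \hfill $\square$

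\bigskip\noindent
{\it Proof of Theorem {\rm \ref{main}}:} We argue by induction on $n$. If $n = 2$, let $\Gamma$ be trivial. Otherwise the induction hypothesis provides a countable group $\Gamma$ with $\dim H^k_b(\Gamma) = b_{k+1}$ for $2 \le k \le n-1$ and $H^k_b(\Gamma) = 0$ for $k \ge n$.

Apply Theorem \ref{tripod} to the action of Proposition \ref{shift}, together with $b_2$ copies of the trivial group acting on three points. The resulting group satisfies
\begin{equation*}
H^2_b(G) \cong H^1_b(\Gamma) \oplus \IR^{b_2} = \IR^{b_2}, \qquad H^k_b(G) \cong H^{k-1}_b(\Gamma), \quad \forall k \ge 3\,.
\end{equation*}
This gives every finite value of $\bcd$ other than $1$. The value $\infty$ is taken by Thompson's group $T$. \hfill $\square$

\bigskip
The construction gives no finite presentations, and it prescribes dimensions rather than cup products.

\medskip\noindent
{\bf Question:} Is the real cohomology algebra of every simply connected finite complex the bounded cohomology algebra of a group? Can the groups of Theorem \ref{main} be chosen finitely presented?

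\end{document}
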